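\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The lifespan of solutions of Boussinesq's equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boussinesq's equation for water waves is ill-posed, so the first question about its initial value problem is which data have a solution, and for how long. Charlier and Lenells answered this for Schwartz class data that satisfy certain spectral assumptions and a zero-mean condition. We answer it for all real data $u(\cdot,0)=u_0$, $u_t(\cdot,0)=v_0'$ such that $u_0$, $v_0$ and their derivatives are bounded. The maximal existence time is given by an explicit formula in terms of a Weyl function of the Lax operator at large values of the spectral parameter. Before that time there is exactly one bounded weak solution. It is smooth, it is obtained from a linear problem, and it inherits rapid decay, periodicity or almost periodicity from the data. For Schwartz class data the formula reduces to the Gaussian decay rate of one reflection coefficient, whatever solitons or spectral singularities are present.
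\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Long waves of small amplitude in a channel are modeled by the equation
\begin{equation}\label{B}
u_{tt}=u_{xx}+(u^2)_{xx}+u_{xxxx},
\end{equation}
which goes back to Boussinesq \cite{B1872}. Here $u(x,t)$ is real. We also use the first-order form
\begin{equation}\label{sys}
u_t=v_x,\qquad v_t=u_x+(u^2)_x+u_{xxx}.
\end{equation}
Up to lower-order terms, $v+u_x$ solves the heat equation and $v-u_x$ solves the backward heat equation. Smooth data therefore need not have a solution, and a solution that exists may stop existing at a finite time.

In this paper we determine the maximal existence time for every pair of real initial data of \eqref{sys} with bounded derivatives of all orders, and we construct the solution up to that time. We assume neither decay nor anything about the spectrum.

\subsection{Background}
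Zakharov \cite{Z} found a Lax pair for \eqref{B} whose $x$-part has order three. If the term $u_{xx}$ is deleted, decaying solutions correspond to operators with decaying coefficients. That case was treated by Deift, Tomei and Trubowitz \cite{DTT}. The scattering theory of such operators was developed further in \cite{BDT} and, with arbitrary spectral singularities, by Deift and Zhou \cite{DZ}.

For decaying solutions of \eqref{B} itself, the inverse scattering transform is due to Charlier and Lenells \cite{CL}. They define a time $T$ from the decay of a reflection coefficient $r_1$, and prove that a unique Schwartz class solution exists on $[0,T)$ and blows up at $T$ if $T<\infty$ \cite[Theorems 2.8, 2.9 and 2.12]{CL}. Their solution of the initial value problem has three hypotheses: there are no solitons, the scattering matrix behaves generically at the thresholds $k=\pm1$, and $\int u_t(x,0)\,dx=0$. In \cite{CLsol} the first hypothesis is relaxed. The scattering coefficient $s_{11}$ may then have finitely many simple zeros off the jump contour, subject to further conditions. Charlier \cite{C} constructed solutions with many different blow-up rates from special non-generic scattering data. We know of no earlier result that gives the lifespan for all Schwartz class data, or for general bounded data.

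\subsection{Description of main results}
\begin{enumerate}[$-$]
\item Theorem \ref{direct} attaches a Weyl function $m(x,z)$ to the data. It is defined for large $z$ away from two lines. Formula \eqref{T} extracts a number $T\in[0,\infty]$ from $m$.
\item Theorem \ref{inverse} constructs a solution on $[0,T)$ from $m$.
\item Theorem \ref{ivp} shows that it is the only bounded weak solution, and that it is Schwartz, periodic or almost periodic in $x$ if the data are.
\item Theorem \ref{blowup} shows that no bounded weak solution lives beyond $T$.
\item Theorem \ref{schwartz} identifies $T$ with the time of \cite{CL} when $u_0,v_0$ are Schwartz. Corollaries \ref{global} and \ref{compact} then characterize the global solutions and show that nonzero compactly supported $u_0,v_0$ have no solution at all.
\end{enumerate}
In particular, the spectral hypotheses can be deleted from the existence, uniqueness, blow-up and global existence theorems of \cite{CL,CLsol}. With $T$ defined by \eqref{T}, so can the zero-mean condition. We do not study the behavior of solutions as $t\to T$, and we do not extend the long-time asymptotics of \cite{CL}.

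\subsection{Method}
We never decompose the bounded part of the spectrum into reflection coefficients and poles. The unknown is an entire function of the spectral parameter, constrained only at infinity, and the bounded part of the spectrum enters only through the positivity of a spectral measure.

Several ingredients are borrowed. Bypassing a bounded part of the spectral plane is an idea of Zhou \cite{Zh}; see also \cite{DZ,JLPS}. Building a flow from Weyl functions within the theory of Sato and Segal--Wilson \cite{SW}, with an analytic approximation of the Weyl function near the exceptional set, is Kotani's approach to KdV \cite{K}; see also \cite{KKZ}. We solve our linear problem by the nonlocal $\db$-method \cite{ZM}, which was applied to \eqref{B} in \cite{BZ}. Our vanishing lemma starts, like those of \cite{DTT,CL}, by integrating a function with a nonnegative jump. The Carleman estimate of Section \ref{ivpsec} is of a type that is classical for backward parabolic equations \cite{LP}.

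\subsection{Organization of the paper}
Section \ref{mainsec} contains the statements. The direct and inverse problems occupy Sections \ref{directsec} and \ref{inversesec}. Uniqueness and persistence are proved in Section \ref{ivpsec}, and blow-up in Section \ref{blowupsec}. Section \ref{schwartzsec}, on Schwartz class data, is the only one that uses results of \cite{CL}.

\subsection{Notation}
\begin{enumerate}[$-$]
\item $C,c>0$ are constants whose values may vary.
\item $D=-i\partial_x$, $\db=\partial/\partial\bar z$, $\omega=e^{2\pi i/3}$, $\nu=e^{\pi i/6}$, and $A^*$ is the conjugate transpose of $A$.
\item $C_b^k$ consists of the functions whose derivatives of order at most $k$ are continuous and bounded, $C_b^\infty=\bigcap_kC_b^k$, and $\mathcal S(\R)$ is the Schwartz space.
\item $E_R=\{z:|z|>R,\ \dist(z,\nu\R\cup\bar\nu\R)>1\}$.
\item $\Omega=\{z:|\im z^3|\le|\re z^3|\}$ is the union of the six sectors $|\arg z-j\pi/3|\le\pi/12$.
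\item ``Interpolation'' refers to the Landau--Kolmogorov inequality $\|F^{(j)}\|_\infty\le C\|F\|_\infty^{1-j/N}\|F^{(N)}\|_\infty^{j/N}$ on a line or half-line.
\end{enumerate}

\section{Main results}\label{mainsec}
Throughout, $u_0,v_0\in C_b^\infty(\R)$ are real and $u_1=v_0'$. Every real $u_1\in\mathcal S(\R)$ has this form, whatever its mean.

\subsection{The direct problem}
Put
\begin{equation}\label{L}
L=D^3+2pD+(Dp)+q,\qquad p=-\frac{2u_0+1}{8},\qquad q=-\frac{v_0}{4\sqrt3}.
\end{equation}
The function $\psi=\exp(i\int_0^xm\,dx')$ solves $L\psi=z^3\psi$ if and only if
\begin{equation}\label{ric}
D^2m+3mDm+m^3+2pm+Dp+q=z^3.
\end{equation}
Write $\|\mu\|_z=\|\mu\|_\infty+|z|^{-1}\|\mu_x\|_\infty$.

\begin{theorem}[The Weyl function]\label{direct}
There are an absolute constant $\delta>0$ and a number $R$, depending only on a bound for $u_0,v_0$ in $C_b^2$, such that for $z\in E_R$ equation \eqref{ric} has exactly one solution $m(\cdot,z)$ with $\|m-z\|_z\le\delta$. It is smooth in $x$ and analytic in $z$. As $z\to\infty$ in $E_R$,
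\begin{equation}\label{exp}
m(x,z)\sim z+\sum_{j\ge1}\frac{m_j(x)}{z^j},\qquad m_1=-\frac{2p}3,\quad m_2=\frac{Dp-q}3,
\end{equation}
with $m_j\in C_b^\infty$. The expansion is uniform in $x$ and may be differentiated any number of times in $x$.
\end{theorem}

The lifespan measures how nearly $m$ continues analytically across the line $\nu\R$. Fix a large $R_0$. For $b\in\{2,5\}$ let $\Lambda_b=\{\xi:|\im\xi|=b,\ |\re\xi|\ge R_0\}$, oriented with the strip $|\im\xi|<b$ on the left, and set
\[
\mathcal I_b[F](\zeta)=\frac1{2\pi i}\int_{\Lambda_b}F(\xi)\,\frac{e^{-(\xi-\zeta)^4}}{\xi-\zeta}\,d\xi .
\]
Define
\[
\mathfrak r(\kappa)=\sup\big\{|\mathcal I_2[m(x,\nu\,\cdot)](\zeta)|:x\in\R,\ |\re\zeta|=\kappa,\ 3\le|\im\zeta|\le4\big\}
\]
and
\begin{equation}\label{T}
T=\liminf_{\kappa\to+\infty}\frac{-\log\mathfrak r(\kappa)}{3\kappa^2}\in[0,\infty].
\end{equation}
Changing $R_0$ changes $\mathfrak r$ by $O(e^{-\kappa^4/4})$, so it does not affect $T$.

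\subsection{The inverse problem}
Let $f(x,z)$ be the column vector with entries $1$, $m$, $m^2+Dm$.

\begin{problem}\label{prob}
Given $(x,t)$, find an entire function $g(x,t,\cdot):\C\to\C^{1\times3}$ such that
\begin{enumerate}[$(a)$]
\item $|g(x,t,\lambda)|\le Ce^{C|\lambda|^{2/3}}$ for some $C$;
\item $n(x,t,z):=g(x,t,z^3)f(x,z)e^{-i\sqrt3z^2t}=1+O(1/z)$ as $z\to\infty$ in $\Omega$.
\end{enumerate}
\end{problem}

\begin{theorem}[Solution of the inverse problem]\label{inverse}
Suppose $T>0$. Problem \ref{prob} has a unique solution for each $(x,t)\in\R\times[0,T)$. The limit $n_1=\lim_{z\to\infty}z(n-1)$ exists and is smooth, and
\begin{equation}\label{rec}
u=u_0-6i\,\partial_xn_1,\qquad v=-6i\,\partial_tn_1
\end{equation}
is a real solution of \eqref{sys} with initial data $u_0,v_0$. It belongs to $C_b^\infty(\R\times[0,\tau])$ for each $\tau<T$.
\end{theorem}

\subsection{Solution of the initial value problem}
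\begin{definition}
Let $\tau\in(0,\infty]$. A \emph{bounded weak solution} on $[0,\tau)$ with data $u_0,u_1$ is a real measurable function $u$, bounded on $\R\times[0,\tau']$ for each $\tau'<\tau$, whose extension by zero to $t<0$ satisfies
\[
u_{tt}-(u+u^2+u_{xx})_{xx}=u_0(x)\delta_0'(t)+u_1(x)\delta_0(t)
\]
in the sense of distributions on $t<\tau$. A \emph{Schwartz class solution} is a smooth solution for which $u(\cdot,t)$ is bounded in $\mathcal S(\R)$ on each $[0,\tau']$.
\end{definition}

\begin{theorem}[Existence and uniqueness]\label{ivp}
For $0<\tau\le T$, the function $u$ in \eqref{rec} is the only bounded weak solution of \eqref{B} on $[0,\tau)$ with data $u_0,u_1$. If $u_0,u_1\in\mathcal S(\R)$, it is a Schwartz class solution. If $u_0,v_0$ have a common period, or are almost periodic, then the same holds for $u(\cdot,t),v(\cdot,t)$.
\end{theorem}

\subsection{Blow-up}
\begin{theorem}[The lifespan equals $T$]\label{blowup}
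If $\tau>T$, then \eqref{B} has no bounded weak solution on $[0,\tau)$ with data $u_0,u_1$.
\end{theorem}

\subsection{Schwartz class data and global solutions}
Let $u_0,v_0\in\mathcal S(\R)$. We recall the reflection coefficient of \cite{CL}. Put $l_j(k)=i(\omega^jk+(\omega^jk)^{-1})/(2\sqrt3)$ and $\mathcal L=\diag(l_1,l_2,l_3)$, and let $\mathsf P$ have columns $(1,l_j,l_j^2)^{\mathsf T}$. Define $\mathsf U(x,k)$ by requiring that $\mathsf P\mathsf U\mathsf P^{-1}$ have last row $(-\frac{u_0'}4-\frac{iv_0}{4\sqrt3},-\frac{u_0}2,0)$ and other rows zero. Set
\[
X(x,k)=I-\int_x^\infty e^{(x-y)\mathcal L}(\mathsf UX)(y,k)e^{-(x-y)\mathcal L}dy,\qquad
s(k)=I-\int_\R e^{-y\mathcal L}(\mathsf UX)(y,k)e^{y\mathcal L}dy,
\]
and $r_1=s_{12}/s_{11}$. Since $s_{11}(i/\kappa)\to1$ as $\kappa\to+\infty$, the number $r_1(i/\kappa)$ is defined for large $\kappa$ for all such data.

\begin{theorem}[Lifespan for Schwartz class data]\label{schwartz}
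For all real $u_0,v_0\in\mathcal S(\R)$,
\begin{equation}\label{Tr}
T=\liminf_{\kappa\to+\infty}\frac{-4\log|r_1(i/\kappa)|}{\kappa^2}.
\end{equation}
This is also the supremum of the $t\ge0$ for which $e^{\kappa^2t/4}r_1(i/\kappa)$ and its derivatives decrease rapidly, which is the time defined in \cite{CL}.
\end{theorem}

Theorems \ref{ivp}--\ref{schwartz} give the first of the following corollaries at once.

\begin{corollary}[Global solutions]\label{global}
Real data $u_0,v_0\in\mathcal S(\R)$ have a Schwartz class solution for all $t\ge0$ if and only if $r_1(i/\kappa)=O(e^{-a\kappa^2})$ as $\kappa\to+\infty$ for every $a$. In particular, it suffices that $r_1$ vanish on the segment $[0,i]$ near $0$.
\end{corollary}

\begin{corollary}[Compactly supported data]\label{compact}
If $u_0,v_0$ have compact support and are not both zero, then $T=0$.
\end{corollary}

\section{The direct problem}\label{directsec}

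\subsection{Lax pair}
Let $u,v$ be smooth, possibly complex, functions of $(x,t)$. Define $p,q,L$ from them as in \eqref{L}, and let $H=\sqrt3(D^2+\frac43p)$. Expanding the commutator gives
\begin{equation}\label{lax}
L_t-i[H,L]=2(p_t-\sqrt3q_x)D+\big(D(p_t-\sqrt3q_x)\big)+q_t-\tfrac1{\sqrt3}(p_{xxx}-8pp_x).
\end{equation}
This operator vanishes if and only if \eqref{sys} holds. In the rest of this section $t=0$.

\subsection{Proof of Theorem \ref{direct}}
With $m=z+\mu$, equation \eqref{ric} reads $B_z\mu+\mathcal N(\mu)=0$, where
\[
B_z=D^2+3zD+3z^2,\qquad \mathcal N(\mu)=3\mu D\mu+3z\mu^2+\mu^3+2p(z+\mu)+Dp+q.
\]
We have $B_z=(D-a)(D-b)$ with $a=(\omega-1)z=-\sqrt3\bar\nu z$ and $b=(\omega^2-1)z=-\sqrt3\nu z$. For $z\in E_R$, both $|\im a|$ and $|\im b|$ exceed $\sqrt3$. So $D-a$ and $D-b$ have no bounded null solutions, and their inverses on $L^\infty$ have norm less than $1$. The identities
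\[
B_z^{-1}=\frac{(D-a)^{-1}-(D-b)^{-1}}{a-b},\qquad DB_z^{-1}=\frac{a(D-a)^{-1}-b(D-b)^{-1}}{a-b}
\]
give $\|B_z^{-1}F\|_z\le C|z|^{-1}\|F\|_\infty$ with an absolute constant. For $\mu\in C_b^1$, equation \eqref{ric} is equivalent to $\mu=\mathcal T(\mu):=-B_z^{-1}\mathcal N(\mu)$. On the ball $\|\mu\|_z\le\delta\le1$, the derivative of $\mathcal T$ satisfies
\begin{equation}\label{contr}
\|\mathcal T'(\mu)\|\le C(\delta+\|p\|_\infty/|z|)\le\tfrac12
\end{equation}
if $\delta$ is small and $R$ is large.

Insert the series \eqref{exp} in \eqref{ric}. The coefficient of $z^{2-j}$ expresses $3m_j$ as a differential polynomial in $p,q,m_1,\dots,m_{j-1}$. This determines the $m_j$. The truncation $\mu_N=\sum_{j\le N}m_jz^{-j}$ solves the equation up to $O(z^{1-N})$, so $\|\mathcal T(\mu_N)-\mu_N\|_z=O(z^{-N})$. The case $N=1$ and \eqref{contr} show that $\mathcal T$ preserves the ball for large $R$. It therefore has a unique fixed point $\mu$ there, and $\|\mu-\mu_N\|_z=O(z^{-N})$ for every $N$. The fixed point is a uniform limit of iterates, so it is analytic in $z$. By the equation, each $x$-derivative of $\mu$ is bounded by a power of $|z|$. Since $N$ is arbitrary, interpolation shows that \eqref{exp} may be differentiated. \qed

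\subsection{Orthogonality}
Call $\vec y=(y,Dy,D^2y)^{\mathsf T}$ the jet of $y$. The solution $\psi(x,z)=\exp(i\int_0^xm\,dx')$ has jet $\psi f$. Let
\[
[y,\tilde y]=\vec{\tilde y}^{\,*}J\vec y,\qquad J=\begin{pmatrix}2p&0&1\\0&1&0\\1&0&0\end{pmatrix}.
\]
Since $p,q$ are real, $Ly=\lambda y$ and $L\tilde y=\tilde\lambda\tilde y$ imply Lagrange's identity
\begin{equation}\label{lag}
\partial_x[y,\tilde y]=i\big(\lambda-\bar{\tilde\lambda}\big)\,y\,\bar{\tilde y}.
\end{equation}

\begin{lemma}\label{orth}
Let $z\in E_R$ be large. Then $w(x,z):=f(x,\bar z)^*Jf(x,z)=3z^2+O(1)$. If $z'\in\{\omega z,\omega^2z\}$ also lies in $E_R$, then $f(x,\bar z')^*Jf(x,z)=0$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{exp}. By \eqref{lag}, $[\psi(\cdot,z),\psi(\cdot,\bar z')]$ is independent of $x$. Its modulus is at most $C|z|^2\exp(-x\im(z-z')+C|x/z|)$. As $|\im(z-z')|>\sqrt3$, this tends to zero at one end of the line.
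\end{proof}

\subsection{The Weyl matrix}
Fix $x_0$, and evaluate jets, $J$, $f$ and $w$ at $x_0$. For $\lambda\notin\R$, let $V_\pm(\lambda)\subset\C^3$ consist of the jets of the solutions of $Ly=\lambda y$ that lie in the Sobolev space $H^3$ near $\pm\infty$.

\begin{lemma}\label{weyl}
We have $\C^3=V_+\oplus V_-$, and the corresponding projections $\Pi_\pm(\lambda)$ are analytic on $\C\setminus\R$. The matrix $\mathcal M=i(\Pi_+-\Pi_-)J^{-1}$ satisfies $\mathcal M(\bar\lambda)=\mathcal M(\lambda)^*$, and $\im\mathcal M(\lambda)\ge0$ for $\im\lambda>0$. For large nonreal $\lambda$ with $|\im\lambda|\le|\re\lambda|$,
\begin{equation}\label{proj}
\Pi_\pm(\lambda)=\sum_{z^3=\lambda,\ \pm\im z>0}\frac{f(z)f(\bar z)^*J}{w(z)}.
\end{equation}
\end{lemma}
\begin{proof}
By the Kato--Rellich theorem, $L$ is self-adjoint with domain $H^3(\R)$. Hence $V_+\cap V_-=\{0\}$. Let $y$ be the solution with a given jet, and let $\chi$ be smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Then
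\[
y_-=\chi y-(L-\lambda)^{-1}(L\chi-\chi L)y,\qquad y_+=y-y_-
\]
are solutions whose jets lie in $V_-$ and $V_+$ and are analytic in $\lambda$. This proves the first claim.

With $d=J\vec y$, identity \eqref{lag} gives
\[
\im(d^*\mathcal Md)=\re[y_+-y_-,y_++y_-]=2\im\lambda\Big(\int_{x_0}^\infty|y_+|^2+\int_{-\infty}^{x_0}|y_-|^2\Big).
\]
If $\tilde y$ is a solution for $\bar\lambda$, then \eqref{lag} gives $[y_+,\tilde y_+]=[y_-,\tilde y_-]=0$. Hence $[y_+-y_-,\tilde y]=-[y,\tilde y_+-\tilde y_-]$, which is the symmetry of $\mathcal M$.

By Lemma \ref{orth}, the three vectors $f(z)$ with $z^3=\lambda$ form a basis, and the dual basis is $f(\bar z)^*J/w(z)$. It remains to see that $f(z)\in V_\pm$ when $\pm\im z>0$. In the four sectors of $\Omega$ away from the real axis this follows from \eqref{exp}. In the other two, $\im z$ and $\im\lambda$ have the same sign, and
\[
[\psi,\psi]=(z^2+|z|^2+\bar z^2+O(1))|\psi|^2
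\]
is comparable to $|z|^2|\psi|^2$, uniformly in $x$. So $\partial_x[\psi,\psi]=-2\im\lambda\,|\psi|^2$ forces $\psi$ to decay exponentially at $\pm\infty$ when $\pm\im\lambda>0$.
\end{proof}

Thus $\mathcal M$ is a matrix Herglotz function. Let $\rho\ge0$ be the matrix measure in its Herglotz representation. Then $\mathcal M=O(\lambda)$ for large $\lambda$ with $|\im\lambda|\ge|\re\lambda|$, and for every $r$,
\begin{equation}\label{herg}
\mathcal M(\lambda)-\int_{(-r,r)}\frac{d\rho(\lambda')}{\lambda'-\lambda}\quad\text{extends analytically to }|\lambda|<r.
\end{equation}
By \eqref{proj} and Stieltjes inversion, for large real $\lambda=z^3$ with $z\in\R$,
\begin{equation}\label{dens}
d\rho=\frac{f(z)f(z)^*}{\pi w(z)}\,d\lambda.
\end{equation}

\subsection{A smooth extension of $m$}
We first list some properties of $\mathcal I_b$. Let $|\im\zeta|\le4$, $\big||\im\zeta|-b\big|\ge1$ and $\kappa=|\re\zeta|\to\infty$. The kernel of $\mathcal I_b$ is $O(e^{-|\re(\xi-\zeta)|^4/2})$. In particular, closing the contour by vertical segments at $\re\xi=\pm R_0$ costs $O(e^{-\kappa^4/4})$. The kernel bound and Cauchy's formula give the following for polynomially bounded $F$.
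\begin{enumerate}
\item[(I1)] If $F$ is analytic for $|\im\xi|\le b$, $|\re\xi|\ge R_0$, then $\mathcal I_b[F](\zeta)$ equals $F(\zeta)+O(e^{-\kappa^4/4})$ for $|\im\zeta|<b$, and is $O(e^{-\kappa^4/4})$ for $|\im\zeta|>b$.
\item[(I2)] If $F$ is analytic for $2\le|\im\xi|\le5$, $|\re\xi|\ge R_0$, then $\mathcal I_5[F]-\mathcal I_2[F]=F+O(e^{-\kappa^4/4})$ for $3\le|\im\zeta|\le4$.
\item[(I3)] If $F=O(\xi^{-N})$ on $\Lambda_b$, then $\mathcal I_b[F]=O(\kappa^{-N})$. If $F=O(e^{-a|\xi|^2})$ on $\Lambda_b$ with $a>0$, then $\mathcal I_b[F]=O(e^{-a'\kappa^2})$ for all $a'<a$.
\end{enumerate}

\begin{lemma}\label{ext}
There is a smooth function $\tilde m$ on $\R\times\C$, with all derivatives bounded for $z$ in compact sets, that has the following properties. Write $\tilde f=(1,\tilde m,\tilde m^2+D\tilde m)^{\mathsf T}$. All statements are uniform in $x$.
\begin{enumerate}[$(a)$]
\item $\tilde m=z$ near $z=0$, and $\tilde m=m$ for large $z\in\Omega$.
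\item The matrix $\mathsf F=(\tilde f(z),\tilde f(\omega z),\tilde f(\omega^2z))$ is invertible for $z\ne0$, and $\mathsf F^{-1}\diag(1,z,z^2)$ is bounded.
\item $\db\tilde f(x,z)=\sum_{j=0}^2a_j(x,z)\tilde f(x,\omega^jz)$ with smooth scalar $a_j$ that vanish near $z=0$. For $0\le\tau<T$, all $(x,t)$-derivatives of
\[
b_j(x,t,z):=a_j(x,z)\,e^{i\sqrt3(\omega^{2j}-1)z^2t}
\]
decrease rapidly as $z\to\infty$, uniformly on $\R\times[0,\tau]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\epsilon\in\{\nu,\bar\nu\}$ and large $z$ with $\dist(z,\epsilon\R)\le4$, put $h_\epsilon(x,z)=\mathcal I_5[m(x,\epsilon\,\cdot)](z/\epsilon)$. This is analytic in $z$. Apply (I1) to the truncations of \eqref{exp} and (I3) to the remainders. It follows that $h_\epsilon$ also has the expansion \eqref{exp}, with all $x$-derivatives.

Let $\chi_\epsilon(z)=\chi(\im(z/\epsilon))$, where $\chi\in C_c^\infty(-4,4)$ takes values in $[0,1]$ and equals $1$ on $[-3,3]$. Let $\chi_0:\C\to[0,1]$ be smooth, equal to $0$ for $|z|\le R_1$ and to $1$ for $|z|\ge2R_1$. Set
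\[
\tilde m=z+\chi_0\Big((1-\chi_\nu-\chi_{\bar\nu})(m-z)+\sum_\epsilon\chi_\epsilon(h_\epsilon-z)\Big).
\]
Then $(a)$ holds. Moreover, $\diag(1,z,z^2)^{-1}\mathsf F$ differs from the Vandermonde matrix of $1,\omega,\omega^2$ by $O(R_1^{-2})$. This gives $(b)$ for large $R_1$, and the $a_j$ are the entries of $\mathsf F^{-1}\db\tilde f$.

For $|z|>2R_1$ we have $\db\tilde m=\sum_\epsilon(h_\epsilon-m)\db\chi_\epsilon$, which is supported where $3\le\dist(z,\epsilon\R)\le4$. Near $\bar\nu\R$, the difference $h_{\bar\nu}-m$ decreases rapidly with all its $x$-derivatives, because both terms have the same expansion. There we also have
\[
\im\big((\omega^{2j}-1)z^2\big)=j\tfrac{\sqrt3}2|z|^2+O(z),\qquad j=1,2,
\]
so the exponentials in $b_j$ have modulus at most $1$ for $t\ge0$ and large $z$.

Near $\nu\R$, (I2) and \eqref{T} give $h_\nu-m=O(e^{-3\tau'|z|^2})$ for every $\tau'<T$. All $x$-derivatives of $h_\nu-m$ are bounded, so by interpolation they obey this estimate too, again for every $\tau'<T$. The exponentials have modulus at most $e^{3t|z|^2}$. Choosing $\tau'>\tau$ proves $(c)$.
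\end{proof}

\section{The inverse problem}\label{inversesec}

\subsection{A vanishing lemma}
We need the following classical fact.
\begin{enumerate}
\item[(W)] A function that is analytic in a sector of opening $2\pi/3$, bounded and continuous up to the boundary, and $O(e^{-c|z|^2})$ on one side vanishes identically.
\end{enumerate}
Indeed, the power $3/2$ maps the sector to a half-plane, and the logarithm of the boundary modulus is then not Poisson integrable.

\begin{lemma}\label{van}
Let $x_0\in\R$ and $t\ge0$. Let $g$ be an entire row vector with $|g(\lambda)|\le Ce^{C|\lambda|^{2/3}}$. If
\[
N(z):=g(z^3)f(x_0,z)e^{-i\sqrt3z^2t}=O(1/z)\qquad\text{as $z\to\infty$ in }\Omega,
\]
then $g\equiv0$.
\end{lemma}
\begin{proof}
\emph{Step 1: $g\,d\rho=0$.} Let $F(\lambda)=g(\lambda)\mathcal M(\lambda)g(\bar\lambda)^*$. For large nonreal $\lambda$ with $|\im\lambda|\le|\re\lambda|$, formula \eqref{proj} gives
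\[
F(\lambda)=i\sum_{z^3=\lambda}\sgn(\im z)\frac{N(z)\overline{N(\bar z)}}{w(z)}=O(|\lambda|^{-4/3}),
\]
because the time exponentials cancel. In the two remaining sectors $F$ is analytic and has order at most $2/3$. By the Phragm\'en--Lindel\"of principle, the same bound holds there.

Consider the nonnegative scalar measure $d\sigma=g\,d\rho\,g^*$. By \eqref{herg}, the function $F(\lambda)-\int_{(-2r,2r)}(\lambda'-\lambda)^{-1}d\sigma(\lambda')$ is analytic for $|\lambda|<2r$. For large $r$, the measure $\sigma$ has a bounded density near $\pm r$ by \eqref{dens}. Fubini's theorem therefore gives
\[
-2\pi i\,\sigma((-r,r))=\oint_{|\lambda|=r}F\,d\lambda=O(r^{-1/3}).
\]
Hence $\sigma=0$. Since $\rho\ge0$, we get $g\,d\rho=0$. By \eqref{dens}, $N(z)=0$ for all large real $z$.

\emph{Step 2: $g=0$.} By Step 1,
\[
g(\lambda)\int_{(-r,r)}\frac{d\rho(\lambda')}{\lambda'-\lambda}=\int_{(-r,r)}\frac{g(\lambda)-g(\lambda')}{\lambda'-\lambda}\,d\rho(\lambda'),
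\]
which is entire. So $g\mathcal M$ extends to an entire function, and so do $g_\pm:=g\Pi_\pm=\frac12(g\mp ig\mathcal MJ)$. They obey a bound of the same form as $g$, since $\mathcal M$ is polynomially bounded for large nonreal $\lambda$.

Let $G(z)=g_+(z^3)e^{-i\sqrt3z^2t}$, an entire function of order at most $2$. Take a large $z$ with $\arg z\in\{\pi/3,2\pi/3\}$, and let $\lambda$ tend to the real number $z^3$ in \eqref{proj}. The real cube root contributes nothing, since $N$ vanishes there. Thus
\[
G(z)=N(z)f(\bar z)^*J/w(z)=O(1/z),\qquad\arg z\in\{\pi/3,2\pi/3\}.
\]
If $t=0$, then $G(\omega z)=G(z)$, so $G\to0$ on six equally spaced rays. The theorems of Phragm\'en--Lindel\"of and Liouville give $G=0$.

If $t>0$, the estimate on the ray $\arg z=\pi/3$ gives $g_+(-r^3)=O(e^{-3tr^2/2})$. Hence $G(-r)=O(e^{-3tr^2/2})$ as $r\to+\infty$. So $G$ is bounded on the rays $\arg z=\pi/3,2\pi/3,\pi$, and by Phragm\'en--Lindel\"of it is bounded between them. Now (W) gives $G=0$.

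In both cases $g_+=0$. The same argument on the opposite rays gives $g_-=0$.
\end{proof}

\subsection{Proof of Theorem \ref{inverse}}
Uniqueness follows from Lemma \ref{van}. Fix $0<\tau<T$. On the space $C_b(\C)$ of bounded continuous functions, define
\[
(K(x,t)n)(z)=\frac1\pi\int_\C\frac{\sum_{j=0}^2b_j(x,t,z')\,n(\omega^jz')}{z-z'}\,dA(z'),
\]
where $dA$ is area measure. Its norm is at most $C\max_j\sup_z(1+|z|)^3|b_j|$. By Lemma \ref{ext}$(c)$, $K$ is smooth on $\R\times[0,\tau]$ in operator norm, with bounded derivatives. It is compact, since it maps the unit ball to an equicontinuous family that is uniformly $O(1/z)$.

\begin{lemma}\label{entire}
If $n\in C_b(\C)$ and $n-Kn$ is constant, then $n(z)=g(z^3)\tilde f(x,z)e^{-i\sqrt3z^2t}$ for an entire row vector $g$ with $|g(\lambda)|\le Ce^{C|\lambda|^{2/3}}$.
\end{lemma}
\begin{proof}
The function $\phi(z)=n(z)e^{i\sqrt3z^2t}$ satisfies $\db\phi(z)=\sum_ja_j(z)\phi(\omega^jz)$ in distributions. This is also the equation satisfied by $\tilde f$. For $z\ne0$, define a row vector $\hat g(z)$ by
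\[
\hat g(z)\tilde f(\omega^jz)=\phi(\omega^jz),\qquad j=0,1,2.
\]
Then $\hat g(\omega z)=\hat g(z)$. Applying $\db$ to the three relations gives $(\db\hat g)\mathsf F=0$. Hence $\hat g(z)=g(z^3)$ with $g$ analytic on $\C\setminus\{0\}$. Near $0$, the function $\phi$ is analytic and $\tilde f=(1,z,z^2)^{\mathsf T}$. Splitting the Taylor series as $\phi=g_0(z^3)+zg_1(z^3)+z^2g_2(z^3)$ shows that $g=(g_0,g_1,g_2)$ is analytic at $0$. The growth bound follows from Lemma \ref{ext}$(b)$.
\end{proof}

\begin{lemma}
The operator $I-K(x,t)$ is invertible, and its inverse is bounded uniformly on $\R\times[0,\tau]$.
\end{lemma}
\begin{proof}
If $n=Kn$, then $n=O(1/z)$, so $n=0$ by Lemmas \ref{entire} and \ref{van}. The Fredholm alternative gives invertibility.

Suppose that the norms of the inverses tend to infinity along a sequence $(x_k,t_k)$. By the Arzel\`a--Ascoli theorem, we may assume that $t_k$ converges and that the translates by $x_k$ of $u_0$, $v_0$ and $\tilde m$ converge locally uniformly with all derivatives. Call the limits $u_0^\infty$, $v_0^\infty$, $\tilde m^\infty$. The first two are real and obey the same bounds as $u_0,v_0$. For large $z\in\Omega$, the function $\tilde m^\infty$ solves their Riccati equation and $\|\tilde m^\infty-z\|_z\le\delta$. So it is their Weyl function there.

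Thus $(a)$--$(c)$ of Lemma \ref{ext} hold for the limiting data on $[0,\tau]$. By the uniform decay in $(c)$, $K(x_k,t_k)$ converges in norm to the operator $K^\infty$ built from $\tilde m^\infty$ at the point $(0,\lim t_k)$. The first paragraph applies to the limiting data and shows that $I-K^\infty$ is invertible. This is a contradiction.
\end{proof}

Let $n=(I-K)^{-1}1$. The function $g$ given by Lemma \ref{entire} solves Problem \ref{prob}. All $(x,t)$-derivatives of $n$ are bounded on $\R\times[0,\tau]\times\C$. By the definition of $\hat g$ for $|z|\ge1$ and Cauchy's formula, $g$ is smooth in $(x,t)$, and its derivatives are entire functions satisfying condition $(a)$ of Problem \ref{prob}. Since $n-1$ is the Cauchy transform of a rapidly decreasing function,
\[
n\sim1+\sum_{j\ge1}n_j(x,t)z^{-j},\qquad n_j\in C_b^\infty(\R\times[0,\tau]),
\]
and this expansion may be differentiated in $x$ and $t$.

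We now derive the Lax pair. Let $z\in\Omega$ be large and put $\nabla=D+m$. Equation \eqref{ric} says that
\[
\nabla f=A(x,z^3)f,\qquad A(x,\lambda)=\begin{pmatrix}0&1&0\\0&0&1\\\lambda-Dp-q&-2p&0\end{pmatrix}.
\]
Applying $\nabla$, $\partial_t+i\sqrt3z^2$ or $z^3$ to $gfe^{-i\sqrt3z^2t}$ therefore replaces $g$ by $Dg+gA$, $g_t$ or $\lambda g$. Consider any expression obtained from $n$ by these operations and by linear combinations with coefficients depending on $(x,t)$. By Lemma \ref{van}, it vanishes as soon as it is $O(1/z)$.

Put $P=-\frac32(Dn_1+m_1)=p-\frac32Dn_1$. Then $(\nabla-z)n=-\frac{2P}{3z}+O(z^{-2})$, and so
\[
\nabla^2n=z^2n-\tfrac43P+O(1/z),\qquad\nabla^3n=z^3n-2Pz+O(1).
\]
Define $Q$ by $(\nabla^3+2P\nabla-z^3)n=-DP-Q+O(1/z)$. Then $P,Q\in C_b^\infty(\R\times[0,\tau])$, and the preceding paragraph gives
\begin{equation}\label{laxn}
\big(\nabla^3+2P\nabla+(DP)+Q\big)n=z^3n,\qquad n_t=i\sqrt3\big(\nabla^2+\tfrac43P-z^2\big)n.
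\end{equation}
So $\Psi=n\psi e^{i\sqrt3z^2t}$ satisfies $L\Psi=z^3\Psi$ and $\Psi_t=iH\Psi$, where $L,H$ now have coefficients $P,Q$. The first-order operator \eqref{lax} thus annihilates $\Psi$. It does not depend on $z$, while $D\Psi/\Psi=z+O(1/z)$, so it is zero. Hence
\[
u=-4P-\tfrac12=u_0-6i\partial_xn_1,\qquad v=-4\sqrt3\,Q
\]
solve \eqref{sys}. At $t=0$, uniqueness gives $g=(1,0,0)$. So $n=1$ for large $z\in\Omega$, and $(P,Q)=(p,q)$.

The function $\hat m=D\Psi/\Psi$ solves \eqref{ric} with coefficients $P,Q$, so its first two coefficients are those in \eqref{exp} with $P,Q$ in place of $p,q$. By \eqref{laxn}, $n_t/n=i\sqrt3(\hat m^2+D\hat m+\frac43P-z^2)$. The coefficient of $1/z$ gives $\partial_tn_1=-2iQ/\sqrt3=iv/6$, which completes \eqref{rec}.

Finally, $(\bar u,\bar v)$ solves \eqref{sys} with the same data as $(u,v)$. Proposition \ref{stab} below, whose proof is independent of this section, shows that they coincide. \qed

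\section{Solution of the initial value problem}\label{ivpsec}

\begin{lemma}\label{reg}
Let $u$ be a bounded weak solution on $[0,\tau)$ with data $u_0,u_1$. Then $u$ agrees almost everywhere with the first component of a solution of \eqref{sys} with data $u_0,v_0$ that lies in $C_b^\infty(\R\times[0,\tau'])$ for each $\tau'<\tau$.
\end{lemma}
\begin{proof}
By Borel's lemma there is $\check u\in C_b^\infty(\R^2)$ that has data $u_0,u_1$ and solves \eqref{B} to infinite order at $t=0$. Let $U=u-\check u$ for $t>0$ and $U=0$ for $t\le0$. For $t<\tau$,
\[
(1-\partial_t^2+\partial_x^4)U=U-(U+2\check uU+U^2)_{xx}+F,\qquad F\in C_b^\infty(\R^2).
\]
Let $\mathcal C^s$ be the H\"older--Zygmund spaces on $\R^2$ in which a $t$-derivative counts as two $x$-derivatives; see \cite[Chapter 5]{Tr}. We use these standard properties: $L^\infty\subset\mathcal C^0$; the space $\mathcal C^s$ is an algebra for $s>0$; and the inverse of $1-\partial_t^2+\partial_x^4$, which is elliptic for this scaling, maps $\mathcal C^s$ to $\mathcal C^{s+4}$.

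Multiply the equation by any $\theta(t)\in C_c^\infty(-\infty,\tau)$. The commutator terms are $\theta''U-2(\theta'U)_t$. Since $U$ is bounded, we get $\theta U\in\mathcal C^2$. In the same way, if $\theta U\in\mathcal C^s$ for all such $\theta$ and some $s>0$, then $\theta U\in\mathcal C^{s+2}$ for all such $\theta$. Hence $\theta U\in C_b^\infty$. It remains to put $v=v_0+\int_0^t(u+u^2+u_{xx})_x\,dt'$.
\end{proof}

\begin{proposition}\label{stab}
Let $(u,v)$ and $(\tilde u,\tilde v)$ be complex solutions of \eqref{sys} in $C_b^\infty(\R\times[0,\tau])$. Put $U=u-\tilde u$, $V=v-\tilde v$ and
\[
\varepsilon(x_0)=\sup_xe^{-|x-x_0|/2}\sum_{j\le3}\big(|\partial_x^jU(x,0)|+|\partial_x^jV(x,0)|\big).
\]
For $0<\tau_0<\tau$ there is $\vartheta>0$ such that
\[
|\partial_x^jU(x_0,t)|+|\partial_x^jV(x_0,t)|\le C_j\,\varepsilon(x_0)^\vartheta,\qquad x_0\in\R,\quad0\le t\le\tau_0,\quad j\ge0.
\]
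The constants depend on the solutions only through bounds for their $C_b^k$ norms.
\end{proposition}
\begin{proof}
Let $W_\pm=V\pm U_x$. Then
\[
\partial_tW_\pm=\pm\partial_x^2W_\pm+((1+u+\tilde u)U)_x,\qquad U_t=U_{xx}+\partial_xW_-.
\]
Put $Z=\sech(x-x_0)(W_+,W_-,U)$ and $\mathsf A=\diag(1,-1,1)\partial_x^2$, a self-adjoint operator. With $\|\cdot\|$ the norm of $L^2(\R)$ and $\varepsilon=\varepsilon(x_0)$, we have, uniformly in $x_0$,
\begin{equation}\label{ineq}
\|Z_t-\mathsf AZ\|\le C\|Z\|_{H^1},\qquad\|Z(0)\|_{H^2}\le C\varepsilon.
\end{equation}

Let $\varphi=e^{-\beta t}$ with $\beta\ge1$, and let $\ell\ge e^{\beta\tau}$. Suppose that $Y\in C^1([0,\tau];H^2)$ vanishes at $t=0$ and $t=\tau$. Put $y=e^{\ell\varphi}Y$ and $\mathsf B=\mathsf A+\ell\varphi'$. Integrating the cross term by parts in $t$ gives
\[
\int_0^\tau e^{2\ell\varphi}\|Y_t-\mathsf AY\|^2dt=\int_0^\tau\big(\|y_t\|^2+\|\mathsf By\|^2+\ell\beta^2\varphi\|y\|^2\big)dt.
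\]
Also $\|y_x\|^2\le\|\mathsf Ay\|\|y\|\le\beta^{-1}\|\mathsf By\|^2+(\beta+\ell\beta\varphi)\|y\|^2$. Since $\ell\varphi\ge1$, we obtain
\begin{equation}\label{carl}
\int_0^\tau e^{2\ell\varphi}\|Y\|_{H^1}^2dt\le\frac3\beta\int_0^\tau e^{2\ell\varphi}\|Y_t-\mathsf AY\|^2dt.
\end{equation}

Choose $\tau_1\in(\tau_0,\tau)$ and a smooth cutoff $\theta(t)$ equal to $1$ on $[0,\tau_1]$ and to $0$ near $\tau$. For $Y=\theta(Z-Z(0))$, \eqref{ineq} gives $\|Y_t-\mathsf AY\|\le C(\|Y\|_{H^1}+\varepsilon+|\theta'|)$. Fix $\beta$ so large that the first term can be absorbed in \eqref{carl}. With $c=\varphi(\tau_0)-\varphi(\tau_1)>0$, we get
\[
\int_0^{\tau_0}\|Z\|^2dt\le C\big(\varepsilon^2e^{2\ell}+e^{-2c\ell}\big).
\]
After enlarging $C$, this holds for all $\ell\ge0$. Optimizing in $\ell$ gives $\|Z\|_{L^2(\R\times[0,\tau_0])}\le C\varepsilon^{2\vartheta}$ for some $\vartheta>0$. All Sobolev norms of $Z$ on this strip are bounded. By the Gagliardo--Nirenberg inequality, each derivative of $Z$ is therefore bounded pointwise by a multiple of $\|Z\|_{L^2}^{1/2}$. Evaluating at $x=x_0$ proves the claim.
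\end{proof}

\begin{proof}[Proof of Theorem \ref{ivp}]
Existence is Theorem \ref{inverse}. Uniqueness follows from Lemma \ref{reg} and Proposition \ref{stab}.

If $u_0,u_1\in\mathcal S(\R)$, then $v_0$ converges rapidly to constants $c_\pm$ at $\pm\infty$. Compare $(u,v)$ with the constant solution $(0,c_\pm)$. The function $\varepsilon(x_0)$ decreases rapidly as $x_0\to\pm\infty$, and so does $\varepsilon(x_0)^\vartheta$. Hence $u$ is a Schwartz class solution. If $c_\pm=0$, then $v(\cdot,t)\in\mathcal S(\R)$ as well.

For the last assertion, compare $(u,v)$ with its translate by a period or an almost period of $(u_0,v_0)$. In the second case $\sup\varepsilon$ is small by interpolation.
\end{proof}

\section{Blow-up}\label{blowupsec}
Near the line $\nu\R$, the Weyl function of a solution obeys a scalar ordinary differential equation in $t$. Its coefficients are analytic across the line, and its backward flow is a strong contraction.

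\begin{lemma}\label{flow}
Let $(u,v)\in C_b^\infty(\R\times[0,\tau])$ be a real solution of \eqref{sys}, and let $m(x,t,z)$ be the Weyl function at time $t$. Let $S=\{z:\dist(z,\nu\R)<5,\ |z|>R_2\}$ with $R_2$ large. There is a function $\Phi(x,z,y)$, analytic in $(z,y)$ for $z\in S$ and $|y-z|<1$, such that
\begin{gather}
|\Phi-z|\le1,\qquad|\partial_y\Phi|\le e^{-3\tau|z|^2+C|z|}\qquad\text{uniformly in }x,\label{lip}\\
m(x,0,z)=\Phi(x,z,m(x,\tau,z)),\qquad z\in S\cap E_R.\label{back}
\end{gather}
\end{lemma}
\begin{proof}
Theorem \ref{direct} holds uniformly in $t$. By \eqref{contr} and the implicit function theorem, $m$ is smooth in $t$ with values in $C_b^1$. By \eqref{ric}, the same is true in each $C_b^k$. By \eqref{lax}, $\psi_1=\psi_t-iH\psi$ solves $L\psi_1=z^3\psi_1$. Hence
\[
\eta:=D(\psi_1/\psi)=m_t-\sqrt3\,\partial_x(m^2+Dm+\tfrac43p)
\]
solves the linearization of \eqref{ric} at $m$. Since $\eta\in C_b^1$, this means $\eta=\mathcal T'(m-z)\eta$. So $\eta=0$ by \eqref{contr}.

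For $z\in S$, the point $z'=\omega^2z$ is near the imaginary axis and lies in $E_R$. The functions
\[
\alpha=\overline{m(x,t,\bar z')},\qquad\gamma=\overline{(m^2+Dm)(x,t,\bar z')}+2p
\]
are thus analytic in all of $S$. They satisfy
\[
\alpha=\omega^2z+O(1/z),\quad\alpha_x=O(1/z),\quad\gamma=\omega z^2+O(1),\quad\gamma_x=O(1).
\]
Lemma \ref{orth} says that $m^2+Dm+\alpha m+\gamma=0$ on $S\cap E_R$. Use this relation twice in the equation $\eta=0$ to remove the $x$-derivatives of $m$. The result is $m_t=\mathcal V(m)$, where
\[
\mathcal V(y)=\sqrt3\,\big(i\alpha(y^2+\alpha y+\gamma)-\alpha_xy-\gamma_x+\tfrac43p_x\big).
\]
For $z\in S$ and $|y-z|\le1$ we have $\mathcal V(z)=O(z)$ and
\[
\mathcal V'(y)=i\sqrt3(\omega^2-1)z^2+O(z)=3(z/\nu)^2+O(z)=3|z|^2+O(z).
\]
So $\mathcal V$ points strictly outward on the circle $|y-z|=1$ when $R_2$ is large, and the backward flow of $y_t=\mathcal V(y)$ preserves the disk. Let $\Phi$ be the flow map from time $\tau$ to time $0$. Then \eqref{back} holds, and $\partial_y\Phi=\exp(-\int_0^\tau\mathcal V'\,dt)$ gives \eqref{lip}.
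\end{proof}

\begin{proof}[Proof of Theorem \ref{blowup}]
By Lemma \ref{reg}, it is enough to show that $T\ge\tau$ whenever there is a solution as in Lemma \ref{flow}. Put $h(x,z)=\Phi(x,z,z)$ and take $R_0>R_2$. By \eqref{lip} and \eqref{back},
\[
|m(x,0,z)-h(x,z)|\le e^{-3\tau|z|^2+C|z|},\qquad z\in\nu\Lambda_2.
\]
The function $h$ is analytic and $O(z)$ in $S$. Apply (I1) to $h$ and (I3) to $m-h$. This gives $\mathfrak r(\kappa)=O(e^{-a\kappa^2})$ for every $a<3\tau$, so $T\ge\tau$.
\end{proof}

\section{Schwartz class data}\label{schwartzsec}
Let $u_0,v_0\in\mathcal S(\R)$ be real. We use the following facts from \cite[Propositions 3.5, 3.9, 3.10 and Lemmas 3.11, 3.14]{CL}. They are established there without the assumptions on solitons and thresholds.
\begin{enumerate}
\item[(S1)] For large $\kappa$, the function $r_1(i/\kappa)$ is smooth and decreases rapidly with all derivatives. The second reflection coefficient $r_2$ of \cite{CL} satisfies $|r_2(i\kappa)|=|r_1(i/\kappa)|$.
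\item[(S2)] For large $|k|$, the equation $M_x-\mathcal LM+M\mathcal L=\mathsf UM$ has a solution that is analytic off the rays $\arg k\in\frac\pi6+\frac\pi3\mathbb Z$ and continuous up to them from each side. It satisfies $M=I+M_1(x)/k+O(k^{-2})$ uniformly in $x$, with $M_1$ bounded and diagonal. At $k=\nu\kappa$ and $k=-\nu\kappa$, the columns of its boundary values obey
\[
[M_+]_3=[M_-]_3+r\,e^{(l_1-l_3)x}[M_-]_1,
\]
with $r=r_1(i/\kappa)$ and $r=r_2(i\kappa)$ respectively.
\item[(S3)] For compactly supported data, $s$ is analytic except at $0$ and the sixth roots of unity. The substitution $k\mapsto\omega k$ permutes the indices of $s$ cyclically, and $k\mapsto1/k$ exchanges the indices $1$ and $2$.
\end{enumerate}
The zeros of Fredholm determinants that are excluded in \cite{CL} do not affect (S2), because $\|\mathsf U(\cdot,k)\|_{L^1}=O(1/k)$.

\subsection{Proof of Theorem \ref{schwartz}}
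Denote the right side of \eqref{Tr} by $T_r$. The map $z=k(1+k^{-6})^{1/3}/(2\sqrt3)$ is conformal near infinity and preserves $\nu\R$. Also $3|z|^2=|k|^2/4+o(1)$. The columns of $\mathsf PMe^{x\mathcal L}$ are $(\psi_j,\psi_j',\psi_j'')^{\mathsf T}$, where $L\psi_j=z^3\psi_j$. By (S2), uniformly in $x$,
\[
\psi_j=e^{l_jx}(1+O(1/z)),\qquad\|D\psi_j/\psi_j-\omega^jz\|_z=O(1/z).
\]
By the uniqueness in Theorem \ref{direct}, $m=D\psi_3/\psi_3$. So for large $z$ the function $m$ extends analytically up to $\nu\R$ from both sides, with $m-z=O(1/z)$. On that line, $\psi_{3+}=\psi_{3-}+r\psi_{1-}$ and $\re l_1=\re l_3$. Hence
\begin{equation}\label{jump}
|m_+-m_-|=\bigg|r\,\frac{\psi_{1-}}{\psi_{3+}}\Big(\frac{D\psi_{1-}}{\psi_{1-}}-m_-\Big)\bigg|=(\sqrt3+o(1))\,|z|\,|r_1(i/|k|)|
\end{equation}
uniformly in $x$, at both ends of the line.

Collapse the contour $\Lambda_2$ in the definition of $\mathfrak r$ onto the real axis. Up to $O(e^{-\kappa^4/4})$, we obtain an integral of $m_+-m_-$ against the same kernel. Estimating it as in (I3) and using \eqref{jump}, we find $T\ge T_r$.

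Conversely, let $0<\tau<T$. By the proof of Theorem \ref{ivp}, $u(\cdot,\tau),v(\cdot,\tau)\in\mathcal S(\R)$. So $m(x,\tau,z)$ also extends up to $\nu\R$, with $m-z=O(1/z)$. By analytic continuation, \eqref{back} holds for both boundary values when $z$ is large. Then \eqref{lip} gives $|m_+-m_-|\le2e^{-3\tau|z|^2+C|z|}$ at $t=0$, and \eqref{jump} gives $T_r\ge\tau$. Since also $T_r\ge0$, this proves \eqref{Tr}.

By (S1) and interpolation on $[\kappa,\infty)$, every derivative of $r_1(i/\kappa)$ is $O(e^{-t\kappa^2/4})$ for each $t<T_r$. This gives the last assertion. \qed

\subsection{Proof of Corollary \ref{compact}}
Suppose that the data have compact support and $T>0$. On a fixed interval, solutions of $Ly=\lambda y$ grow at most by a factor $Ce^{C|\lambda|^{1/3}}$. So $|s(k)|\le Ce^{C|k|}$ for large $k$. By Theorem \ref{schwartz}, $s_{21}(-i\kappa)=s_{12}(i/\kappa)=O(e^{-c\kappa^2})$ as $\kappa\to+\infty$. For large $\kappa_0$, apply (W) to
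\[
s_{21}(-i\kappa)\exp\big(-(e^{-\pi i/3}(\kappa-\kappa_0))^{5/4}\big),\qquad0\le\arg(\kappa-\kappa_0)\le2\pi/3.
\]
We get $s_{21}\equiv0$. By (S3), $s$ is diagonal.

Let $y(x,\xi)$ be the solution of $Ly=(\xi^3-\xi/4)y$ that equals $e^{i\xi x}$ for $x\ge x_1$, where $x_1$ lies to the right of the support. It is entire and of exponential type in $\xi$. For $\xi=-il_3(k)$ it is the $(1,3)$ entry of $\mathsf PXe^{x\mathcal L}$. To the left of the support this matrix equals $\mathsf Pe^{x\mathcal L}s$. Since $s$ is diagonal, $ye^{-i\xi x}$ is bounded in $x$.

Let $\xi\to\infty$ along a ray $\arg\xi\in\frac\pi3\mathbb Z$, and let $z=\xi+O(1/\xi)\in\Omega$ satisfy $z^3=\xi^3-\xi/4$. Expand $y$ in the basis $\psi(\cdot,\omega^jz)$, $j=0,1,2$. By \eqref{exp}, the exponential rates of these solutions are separated, and only the rate for $j=0$ is close to that of $e^{i\xi x}$. So only $j=0$ occurs. Therefore, for fixed $x$,
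\[
y(x,\xi)e^{-i\xi x}=\exp\Big(i\int_{x_1}^x(m-\xi)\,dx'\Big)\to1.
\]
By the theorems of Phragm\'en--Lindel\"of and Liouville, $y=e^{i\xi x}$ for all $x$ and $\xi$. Thus $L=D^3-D/4$, that is, $u_0=v_0=0$. \qed

\begin{thebibliography}{99}
\bibitem{BDT} R. Beals, P. Deift and C. Tomei, \emph{Direct and inverse scattering on the line}, Math. Surveys Monogr. 28, Amer. Math. Soc., 1988.
\bibitem{BZ} L. V. Bogdanov and V. E. Zakharov, The Boussinesq equation revisited, \emph{Phys. D} 165 (2002), 137--162.
\bibitem{B1872} J. Boussinesq, Th\'eorie des ondes et des remous qui se propagent le long d'un canal rectangulaire horizontal, \emph{J. Math. Pures Appl.} 17 (1872), 55--108.
\bibitem{C} C. Charlier, Blow-up solutions of the ``bad'' Boussinesq equation, arXiv:2405.12210.
\bibitem{CL} C. Charlier and J. Lenells, On Boussinesq's equation for water waves, arXiv:2204.02365.
\bibitem{CLsol} C. Charlier and J. Lenells, Direct and inverse scattering for the Boussinesq equation with solitons, arXiv:2302.14593.
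\bibitem{DTT} P. Deift, C. Tomei and E. Trubowitz, Inverse scattering and the Boussinesq equation, \emph{Comm. Pure Appl. Math.} 35 (1982), 567--628.
\bibitem{DZ} P. Deift and X. Zhou, Direct and inverse scattering on the line with arbitrary singularities, \emph{Comm. Pure Appl. Math.} 44 (1991), 485--533.
\bibitem{JLPS} R. Jenkins, J. Liu, P. Perry and C. Sulem, Global existence for the derivative nonlinear Schr\"odinger equation with arbitrary spectral singularities, arXiv:1804.01506.
\bibitem{KKZ} X. Kong, S. Kotani and S. Zhang, Global flows for the KdV hierarchy with initial conditions having no restriction on Schr\"odinger spectra, arXiv:2611.29422.
\bibitem{K} S. Kotani, Construction of KdV flow: a unified approach, arXiv:2107.05428.
\bibitem{LP} M. Lees and M. H. Protter, Unique continuation for parabolic differential equations and inequalities, \emph{Duke Math. J.} 28 (1961), 369--382.
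\bibitem{SW} G. Segal and G. Wilson, Loop groups and equations of KdV type, \emph{Publ. Math. IH\'ES} 61 (1985), 5--65.
\bibitem{Tr} H. Triebel, \emph{Theory of function spaces III}, Birkh\"auser, 2006.
\bibitem{Z} V. E. Zakharov, On stochastization of one-dimensional chains of nonlinear oscillators, \emph{Sov. Phys. JETP} 38 (1974), 108--110.
\bibitem{ZM} V. E. Zakharov and S. V. Manakov, Construction of higher-dimensional nonlinear integrable systems and of their solutions, \emph{Funct. Anal. Appl.} 19 (1985), 89--101.
\bibitem{Zh} X. Zhou, Direct and inverse scattering transforms with arbitrary spectral singularities, \emph{Comm. Pure Appl. Math.} 42 (1989), 895--938.
\end{thebibliography}

\end{document}
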